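# Analytic Coupled Map Lattices with an Exactly Solvable Phase Transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every probabilistic cellular automaton with positive transition probabilities is realised exactly, up to a uniform drift, by a real analytic, uniformly expanding lattice of circle maps with a coupling of finite range. The map lattice is topologically conjugate to an uncoupled one. Its invariant measures of bounded variation correspond one to one to the stationary states of the automaton. As an example we obtain a two-dimensional lattice which loses uniqueness of the SRB measure exactly at Onsager's critical point, with the order parameter and the correlations of the nearest neighbour Ising model. A second example has coexisting phases in one dimension. This provides a short range model of the kind asked for by Just, and the smooth example left open by Bardet and Keller.

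*Keywords:* Phase transition, Analytic expanding map, SRB measure, Ising model, Probabilistic cellular automaton

## 1 Introduction

A smooth expanding map of a finite-dimensional torus has exactly one absolutely continuous invariant probability measure [1]. Whether this survives for infinitely many locally interacting units is a basic question about space time chaos. Bunimovich and Sinai [2] translated lattices of expanding maps into spin systems, and proposed that coherent structures correspond to phase transitions. The high temperature side of this picture is well understood. For weak coupling there is a unique natural measure, with exponential decay of correlations [2–5].

Less is known beyond weak coupling. Just [6] constructed continuous, piecewise linear Markov maps whose symbols follow the mean field Ising model. The coupling is global, and the dynamical system is defined only at finite size. He left open the existence of the infinite system, and asked for a short range model closer to the two-dimensional Ising model.

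Several expanding lattices with short range coupling are known to have a transition. Sakaguchi [7], and Gielis and MacKay [8], let piecewise linear maps depend on the symbols of their neighbours. The latter authors reproduce probabilistic cellular automata exactly, at the price of a discontinuous coupling. Related constructions appear in [9, 10]. Bardet and Keller [11] proved a transition for a linear coupling by comparison with Toom's automaton, and de Maere [12] treated a model based on Stavskaya's automaton. These two proofs use Peierls estimates and do not locate the critical point. For mean field coupling, smooth examples are known [13].

The smooth case with local coupling has, to our knowledge, remained open. Bardet and Keller can make their local map an analytic circle map. They state, however, that they cannot make the coupling a diffeomorphism, and so cannot produce a transition in the class of systems studied in [2–4].

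We construct such a system and solve it exactly. It is defined directly on the infinite lattice. We also identify all of its SRB measures with the stationary states of a spin system, so that the critical point can be located.

The idea of emulating an automaton is taken from [8], and the use of a strongly expanding map as a source of randomness from [11]. What is new is that trigonometric polynomials replace the piecewise constant densities of a Markov partition. For a directed coupling the transfer operator acts on them exactly as a Markov chain does, and all other modes die out.

Section 2 explains the mechanism for two maps. Section 3 gives the general construction, the results and the examples. The longer proofs are in the appendices.

## 2 Two coupled circle maps

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Integrals over $\mathbb T$ are normalised to total mass one, and "degree" means degree as a trigonometric polynomial. If $f$ has degree less than $N$, then for every continuous $\psi$ and every $\theta$

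$$\int f(x)\,\psi(Nx+\theta)\,dx=\int f\;\int\psi , \tag{1}$$

because the two factors share no frequency except zero. So $Nx$ acts as a uniform random angle which is independent of the low modes of $x$.

Choose a real trigonometric polynomial $c\neq0$ of degree $D$ with $\int c=0$ and $|c|<1$. Let $s'=c$ and $r=c/\!\int c^2$. For $|\lambda|\sup|r|\le1$ define $y=Tx$ by

$$y_0+\lambda\, r(x_1)\,s(y_0)=Nx_0,\qquad y_1=Nx_1 . \tag{2}$$

The first equation is of Kepler's type. Its left side is strictly increasing in $y_0$, so it determines $y_0$ analytically. When $Nx_0$ is uniformly distributed, $y_0$ has density $1+\lambda r(x_1)c(y_0)$. This is the usual method of sampling by inverting a distribution function.

Let $N>2D$, and let $\rho$ be a density of degree at most $D$ in each variable. In $\int\varphi(Tx)\rho(x)\,dx$, apply (1) first to $x_0$. After that step, $x_1$ enters only through $Nx_1$ and through a polynomial of degree at most $2D$, so (1) applies again. The image of $\rho$ is therefore

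$$\int\rho(x)\,\bigl(1+\lambda r(x_1)c(y_0)\bigr)\,dx . \tag{3}$$

Now represent a spin $\sigma=\pm1$ by the density $1+\sigma c$. By (3), the product density with spins $(\sigma_0,\sigma_1)$ is mapped to $1+\lambda\sigma_1c(y_0)$. This is a mixture of such products, in which the new spin at site 0 copies $\sigma_1$ with probability $(1+\lambda)/2$. An analytic map thus performs a stochastic spin update without error.

Two more ingredients are needed on a lattice. To make the noise small, $c$ must be close to a square wave. Also, each site is read by several neighbours, and their readings must be uncorrelated. We give each neighbour its own frequency band, as in a Riesz product [14].

## 3 Ising type transition in a locally coupled model

Let $\mathcal A$ be a finite alphabet. Let $U\subset\mathbb Z^d$ consist of $m\ge1$ vectors with positive first coordinate. A probabilistic cellular automaton updates all spins independently, choosing $\sigma'_i$ with probability $p(\sigma_i'|\sigma_{i+U})>0$. We write $P$ for its action on probability measures. Any finite neighbourhood takes this form after a translation, which amounts to viewing the automaton from a moving frame.

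Appendix A provides real trigonometric polynomials $b_\sigma,r_\sigma$, $\sigma\in\mathcal A$, of degree at most $D_0$, with

$$b_\sigma>0,\qquad \int b_\sigma=1,\qquad \sum_\sigma r_\sigma=1,\qquad \int r_\sigma b_\tau=\delta_{\sigma\tau}. \tag{4}$$

Put $M=2D_0+1$, and let $n_u$, $u\in U$, be the numbers $1,M,\dots,M^{m-1}$ in some order. Define

$$h_\sigma(x)=\prod_{u\in U}b_\sigma(n_ux),\qquad
\tilde p(\sigma|\xi)=\sum_{\tau\in\mathcal A^U}p(\sigma|\tau)\prod_{u\in U}r_{\tau_u}(n_u\xi_u),\quad \xi\in\mathbb T^U. \tag{5}$$

The polynomials in Appendix A are chosen so that $\tilde p>0$. By (4), $\sum_\sigma\tilde p(\sigma|\xi)=1$.

If $|k_u|<M$ and $\sum k_un_u=0$, then all $k_u$ vanish. Hence $\int\prod_u f_u(n_ux)\,dx=\prod_u\int f_u$ whenever each $f_u$ has degree at most $2D_0$. In particular, for every $V\subset U$,

$$\int h_\sigma(x)\prod_{u\in V}r_{\tau_u}(n_ux)\,dx=\prod_{u\in V}\delta_{\sigma\tau_u}. \tag{6}$$

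The case $V=\emptyset$ shows that $h_\sigma$ is a probability density. Set

$$q(y|\xi)=\sum_\sigma\tilde p(\sigma|\xi)\,h_\sigma(y),\qquad G(y|\xi)=y+g(y|\xi), \tag{7}$$

where $g$ is the primitive of $q-1$ in $y$ with zero mean. The function $q$ is positive, and has degree at most $D=D_0\sum_un_u$ in each variable. The coupled map lattice $y=Tx$ on $\Omega=\mathbb T^{\mathbb Z^d}$ is defined by

$$G(y_i|x_{i+U})=Nx_i \pmod{2\pi}. \tag{8}$$

It is analytic, translation invariant and of finite range.

Let $\Gamma\ge1$ bound all first partial derivatives of $G$ and of $q/\min q$ on the complex domain where every argument has imaginary part of modulus at most 1. The minimum is over real arguments. Throughout, $N$ is any integer with

$$N\ge140\,m(m+5)(D+1)\Gamma . \tag{9}$$

Note that $D$ and $\Gamma$ do not depend on $N$.

Two Markov kernels connect spins and angles. The kernel $H$ sends $\sigma$ to $\bigotimes_i h_{\sigma_i}(x_i)dx_i$, and $R$ sends $x$ to $\bigotimes_i\tilde p(\cdot|x_{i+U})$. We let them act on measures, as we do $T$.

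To compute $RH$, expand a finite product of factors $\tilde p$ by (5). Each $x_j$ then occurs at most once in each band $n_u$, so (6) gives

$$RH=P. \tag{10}$$

The other composition, $W=HR$, sends $x$ to $\bigotimes_i q(y_i|x_{i+U})dy_i$.

As in [5, 11, 12], an *SRB measure* is an invariant probability measure for which

$$\operatorname{Var}\mu=\sup_i\,\sup_{\|\varphi\|_\infty\le1}\mu(\partial_i\varphi)$$

is finite. Here $\varphi$ runs over $C^1$ functions of finitely many coordinates. Some condition of this kind is needed, since absolute continuity of the marginals alone does not give uniqueness even for weak coupling [15].

Our main result is that, for every automaton as above, the lattice (8) has the following four properties.

**(I)** *$T$ expands all tangent vectors by a factor of at least 3 in the supremum norm. It has the form $T=F\circ\Psi$, where $(Fx)_i=Nx_i$ and the coupling $\Psi$ is an analytic diffeomorphism of $\Omega$. Moreover, $T$ is topologically conjugate to $F$.*

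**(II)** *For every probability measure $\nu$ on spin configurations, $TH\nu=HP\nu$.*

**(III)** *Let $\mu$ be a probability measure with $\operatorname{Var}\mu<\infty$, and let $\varphi$ be a continuous function of the coordinates in a finite set $S$. Then*

$$\bigl|(T^{t+1}\mu)(\varphi)-(HRT^t\mu)(\varphi)\bigr|\le \mathrm{const}\cdot|S|\,(1+\operatorname{Var}\mu)\,2^{-t/5}\,\|\varphi\|_\infty , \tag{11}$$

*with a constant depending only on $d$, $U$ and $D$.*

**(IV)** *$H$ is a bijection from the stationary measures of $P$ onto the SRB measures of $T$.*

Properties (I), (II) and (III) are proved in Appendices A, B and C respectively.

Property (IV) follows from them. If $P\nu=\nu$, then $H\nu$ is invariant by (II), and $\operatorname{Var}H\nu\le\max_\sigma\int|h_\sigma'|$. Conversely, if $\mu$ is an SRB measure, letting $t\to\infty$ in (11) gives $\mu=HR\mu$. The probability measure $\nu=R\mu$ then satisfies $\mu=H\nu$ and $P\nu=RHR\mu=\nu$. Finally, (6) for the band $n_u=1$ gives

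$$(H\nu)\Bigl(\prod_{i\in S}r_{\tau_i}(x_i)\Bigr)=\nu(\sigma_S=\tau), \tag{12}$$

so $H$ is injective.

We now specialise to the Ising model. Take $d=2$, $U=\{1,2\}^2$, $\mathcal A=\{\pm1\}$ and

$$p(\sigma|\tau)=\tfrac12\Bigl(1+\sigma\tanh\bigl(J\textstyle\sum_u\tau_u\bigr)\Bigr),\qquad 0\le J\le1. \tag{13}$$

This is the familiar sublattice heat bath rule (cf. [16]). Let $c$ be the Fejér mean of the square wave,

$$c(x)=\frac4\pi\sum_{1\le k\le D_0,\ k\text{ odd}}\Bigl(1-\frac k{D_0+1}\Bigr)\frac{\sin kx}k,\qquad r=c\Big/\!\int c^2 .$$

Then $|c|<1$, and $b_\sigma=1+\sigma c$, $r_\sigma=(1+\sigma r)/2$ satisfy (4). With $\zeta_u=r(n_u\xi_u)$ one has $\tilde p=(1+\sigma a)/2$, where

$$a=\frac{\tanh4J+2\tanh2J}8\sum_u\zeta_u+\frac{\tanh4J-2\tanh2J}8\sum_u\prod_{u'\ne u}\zeta_{u'} . \tag{14}$$

This is the multiaffine extension of $\tanh(J\sum\tau_u)$, so $|a|\le\tanh4$ on $[-1,1]^4$. Since $\int c^2\to1$ as $D_0\to\infty$, a single large $D_0$ gives $\tilde p>0$ for all $J\in[0,1]$. By compactness, a single $N$ then satisfies (9) for all these $J$.

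We obtain an analytic family $T_J$ which commutes with $x\mapsto-x$. The member $T_0$ is a product of identical analytic expanding circle maps. By (I), $T_J=T_0\circ\Psi_0^{-1}\circ\Psi_J$, so the coupling is a diffeomorphism which reduces to the identity at $J=0$.

Regard $\mathbb Z^2$ as one of the two sublattices of a square lattice. Let $\nu^\pm$ be the marginals on it of the plus and minus states of the nearest neighbour Ising model with coupling $J$. Put $\mu^\pm=H\nu^\pm$ and

$$J_c=\tfrac12\ln(1+\sqrt2).$$

Appendix D derives the following from (II)–(IV).

**(V)** *For $J\le J_c$, the measure $\mu^+=\mu^-$ is the only SRB measure. Every probability measure with $\operatorname{Var}\mu<\infty$ converges weakly to it under iteration.*

**(VI)** *For $J_c<J\le1$, the translation invariant SRB measures are exactly the convex combinations of $\mu^+\ne\mu^-$. The product measure with density $h_\pm$ at every site converges weakly to $\mu^\pm$, and*

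$$\mu^\pm\bigl(r(x_0)\bigr)=\pm\bigl(1-\sinh^{-4}2J\bigr)^{1/8}. \tag{15}$$

**(VII)** *For every finite $S$, $\mu^\pm\bigl(\prod_{i\in S}r(x_i)\bigr)=\nu^\pm\bigl(\prod_{i\in S}\sigma_i\bigr)$. At $J=J_c$, the covariance of $r(x_0)$ and $r(x_{(n,0)})$ is asymptotic to a positive constant times $n^{-1/4}$.*

By (I), all $T_J$ are topologically conjugate, so no change of grammar accompanies the transition. On a finite periodic lattice, $T_J$ is an expanding map of a torus, and has a unique absolutely continuous invariant probability measure for every $J$ [1]. The transition therefore belongs to the infinite system alone.

Coexistence of phases is also possible on a chain. Gács [17] constructed a nearest neighbour automaton on $\mathbb Z$ with positive transition probabilities which remembers a bit. That is, there are a function $\chi:\mathcal A\to\{0,1\}$ and two initial configurations, labelled $k=0,1$, from which $\operatorname{Prob}(\chi(\sigma_i^t)=k)\ge2/3$ for all $i$ and $t$.

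Moving the neighbourhood to $U=\{1,2,3\}$ preserves this property. Limit points of the time averaged distributions are then two different stationary measures. By (I) and (IV) we conclude:

**(VIII)** *There is an analytic, uniformly expanding, translation invariant coupled map lattice on $\mathbb Z$, with a coupling of range three, which has more than one SRB measure.*

## 4 Conclusion

Analyticity, uniform expansion, finite range and conjugacy to an uncoupled system do not together force a unique SRB measure, even in one dimension. Nor do they force exponential decay of spatial correlations when that measure is unique. By (IV), the set of stationary states of any automaton with positive transition probabilities, seen from a moving frame, occurs as the set of SRB measures of such a system.

The construction has limits. The expansion factor in (9) is very large, and no attempt was made to reduce it. The exact identity (II) uses the directed form of the coupling. For $J>J_c$, SRB measures without translation invariance are reduced by (IV) to stationary states of (13), but we have not decided whether any exist. The growth of transients with system size, also raised in [6], is not treated here.

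## Appendix A. Encoding and topological properties

To obtain (4), choose distinct points $z_\sigma\in\mathbb T$ and a continuous partition of unity $\psi_\sigma\ge0$ with $\psi_\sigma(z_\tau)=\delta_{\sigma\tau}$. Let $K_n$ be the Fejér kernel of degree $n$, and put

$$\psi^*_\sigma=K_{D_0}*\psi_\sigma,\qquad b_\sigma(x)=(1-D_0^{-1})K_{D_0}(x-z_\sigma)+D_0^{-1}.$$

The matrix $E_{\sigma\tau}=\int\psi_\sigma^*b_\tau$ has column sums 1, and tends to the identity as $D_0\to\infty$. For large $D_0$, the functions $r_\sigma=\sum_\tau(E^{-1})_{\sigma\tau}\psi^*_\tau$ therefore satisfy (4). They tend uniformly to $\psi_\sigma$.

With $\psi$ in place of $r$, the sum defining $\tilde p$ in (5) is a convex combination of values of $p$. It is thus at least $\min p>0$, whatever its arguments. Hence $\tilde p>0$ for large $D_0$.

To prove (I), read (8) as an equation between real numbers. It defines a lift $\tilde T$ on $\mathbb R^{\mathbb Z^d}$ with

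$$|\tilde Tx-Nx|_\infty\le\sup|g|,\qquad \tilde T(x+2\pi k)=\tilde Tx+2\pi Nk\quad(k\in\mathbb Z^{\mathbb Z^d}).$$

For given $y$, any solution of $x_i=G(y_i|x_{i+U})/N$ lies at bounded distance from $y/N$. On that set the right side is a contraction in $x$, with constant $m\Gamma/N$. So $\tilde T$ is bijective. Its inverse is analytic in $\ell^\infty$ charts, by the implicit function theorem.

The inequality

$$N|x-x'|_\infty\le\Gamma|y-y'|_\infty+m\Gamma|x-x'|_\infty$$

shows that $\tilde T^{-1}$ has Lipschitz constant at most $\Gamma/(N-m\Gamma)\le1/3$. The map $\Psi=\tilde T/N$ commutes with the translations by $2\pi k$. It therefore descends to the required diffeomorphism of $\Omega$.

For the conjugacy we follow Shub [18]. The limits

$$\Theta x=\lim_{t\to\infty}N^{-t}\tilde T^tx,\qquad \Theta'x=\lim_{t\to\infty}\tilde T^{-t}(N^tx)$$

exist uniformly, since consecutive terms differ by $O(N^{-t})$ and $O(3^{-t})$ respectively. Both maps lie at bounded distance from the identity, and commute with the translations by $2\pi k$. They satisfy $\Theta\tilde T=N\Theta$ and $\tilde T\Theta'=\Theta'N$.

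By expansion, two orbits of $\tilde T$, or of multiplication by $N$, which stay at bounded distance must coincide. Hence $\Theta\Theta'$ and $\Theta'\Theta$ are the identity. As a uniform limit of maps of finite range, $\Theta$ is continuous in the product topology. It induces a continuous bijection of the compact space $\Omega$, which is the conjugacy.

## Appendix B. Exact reduction to the spin dynamics

Fix a finite $\Lambda\subset\mathbb Z^d$, and freeze $x_j=0$ outside $\Lambda$. All estimates below are uniform in $\Lambda$. For auxiliary phases $\theta\in\mathbb T^\Lambda$, define $y=T_\theta x$ on $\mathbb T^\Lambda$ by

$$G(y_i|x_{i+U})=Nx_i+\theta_i .$$

Let $L_\theta$ be its transfer operator, so that $\int\varphi\,L_\theta\rho=\int(\varphi\circ T_\theta)\,\rho$, and put $L=L_0$.

Write $Z_i$ for evaluation at $\theta_i=0$, and $A_i$ for averaging over $\theta_i$. For disjoint $B,C\subset\Lambda$ set

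$$L^{C,B}=\prod_{i\in C}(Z_i-A_i)\prod_{i\in B}A_i\prod_{i\in\Lambda\setminus(B\cup C)}Z_i\;L_\theta . \tag{16}$$

The phase $\theta_l$ affects only $y_l$. Averaging over it gives $y_l$ the density $q(\cdot|x_{l+U})$. Therefore

$$\prod_{l\in B}A_l\int\varphi\,L_\theta\rho=\iint\varphi\bigl(y_B,(T_\theta x)_{\Lambda\setminus B}\bigr)\,\rho(x)\prod_{l\in B}q(y_l|x_{l+U})\,dx\,dy_B . \tag{17}$$

In particular, $L^{\emptyset,\Lambda}$ is the finite volume version $W_\Lambda$ of $W$.

Let $Q_i$ be the projection onto frequencies of modulus at most $D$ in the $i$-th variable. We claim that

$$(1-Q_j)L^{C,B}=0\qquad\text{if } j\in B, \tag{18}$$

$$L^{C,B}Q_i=0\qquad\text{if } i\in C\text{ and }(i-U)\cap\Lambda\subset B. \tag{19}$$

Equation (18) holds because, in (17), $\varphi$ is integrated in $y_j$ against a polynomial of degree at most $D$.

For (19), let $\rho=Q_i\rho$ and consider how the integrand of (17) depends on $x_i$. The only components of $T_\theta x$ which involve $x_i$ are those at $i$ and at $i-U$, and the latter belong to $B$. So $\varphi$ depends on $x_i$ and $\theta_i$ only through $Nx_i+\theta_i$. The remaining factor has degree at most $(m+1)D<N$ in $x_i$. By (1), the integral is independent of $\theta_i$, and $Z_i-A_i$ annihilates it.

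Now let $\varphi$ depend only on the coordinates in $S\subset\Lambda$. List $S=\{i_1,i_2,\dots\}$ by nondecreasing first coordinate, and put $B_k=(\Lambda\setminus S)\cup\{i_1,\dots,i_{k-1}\}$. Phases outside $S$ do not affect $\varphi\circ T_\theta$. Telescoping therefore gives

$$\int\varphi\,(L-W_\Lambda)\rho=\sum_k\int\varphi\,L^{\{i_k\},B_k}\rho .$$

The sites of $i_k-U$ have smaller first coordinate than $i_k$, so (19) applies to every term. Each $L^{\{i_k\},B_k}$ is a difference of two Markov operators. Hence

$$\Bigl|\int\varphi\,(L-W_\Lambda)\rho\Bigr|\le2\|\varphi\|_\infty\sum_{i\in S}\|(1-Q_i)\rho\|_{L^1}. \tag{20}$$

Take $\Lambda\supset S\cup(S+U)$, and let $\rho$ be the marginal density of $H\nu$ on $\Lambda$. It has degree at most $D$ in each variable, so the right side of (20) vanishes. Thus $TH\nu=HRH\nu=HP\nu$, which is (II).

## Appendix C. Decay of the high modes

To prove (III) we must show that the right side of (20) decays along the evolution, uniformly in $\Lambda$. We use norms on analytic functions, as in the weak coupling theory [3, 4]. The expansion here is around the Markov operator $W_\Lambda$, about whose mixing properties nothing is assumed.

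For an entire periodic function $\rho$ and $v\in[0,1]^\Lambda$, let $|v|=\sum v_i$ and

$$\rho_v^*(x)=\sup_{z\in\mathbb C^\Lambda,\ |z_i|\le v_i}|\rho(x+z)|,\qquad \|\rho\|_\kappa=\sup_v e^{-\kappa|v|}\int\rho^*_v .$$

This norm dominates the $L^1$ norm, and is nonincreasing in $\kappa$. Since $Q_i$ is convolution with a kernel bounded by $2D+1$, the operator $1-Q_i$ has norm at most $2D+2$.

*Inverse branches.* Define $X(y,\theta)$ by $X_j=0$ outside $\Lambda$ and

$$X_i=\bigl(G(y_i|X_{i+U})-\theta_i\bigr)/N,\qquad i\in\Lambda .$$

This is a finite recursion in order of decreasing first coordinate, so $X$ is entire. The matrix $\partial X/\partial y$ is triangular with diagonal entries $q/N$. Consequently

$$(L_\theta\rho)(y)=N^{-|\Lambda|}\sum_{k\in\{0,\dots,N-1\}^\Lambda}\Bigl[\rho(X)\prod_{i\in\Lambda} q(y_i|X_{i+U})\Bigr]_{X=X(y,\theta+2\pi k)}, \tag{21}$$

which is entire and periodic in $(y,\theta)$.

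Displace real $y,\theta$ by complex $z,\eta$ with $|z_i|\le v_i\le1$ and $|\eta_i|\le w_i\le N/2$. Define $\delta_j=0$ outside $\Lambda$ and

$$\delta_i=\Bigl(\Gamma v_i+\Gamma\sum_u\delta_{i+u}+w_i\Bigr)\Big/N .$$

By (9), $(m+1)\Gamma/N\le1/4$. Induction along the recursion then shows that $\delta_i\le1$, and that $X_i$ moves by at most $\delta_i$. Summing over $i$ gives

$$|\delta|\le2(\Gamma|v|+|w|)/N .$$

The modulus of the $i$-th factor $q$ in (21) grows at most by the factor $\exp(\Gamma v_i+\Gamma\sum_u\delta_{i+u})$. Hence

$$\sup_{z,\eta}|(L_{\theta+\eta}\rho)(y+z)|\le e^{\Gamma|v|+m\Gamma|\delta|}\,(L_\theta\rho^*_\delta)(y).$$

Since $L_\theta$ preserves integrals, we obtain

$$\int\sup_{z,\eta}|(L_{\theta+\eta}\rho)(y+z)|\,dy\le\exp\Bigl(\bigl(2\Gamma+\tfrac\kappa2\bigr)|v|+\frac{2(\kappa+m\Gamma)}N|w|\Bigr)\,\|\rho\|_\kappa . \tag{22}$$

*Two consequences.* With $w=0$, (22) gives

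$$\|L\rho\|_{2\Gamma+\kappa/2}\le\|\rho\|_\kappa . \tag{23}$$

Next write $\|\cdot\|=\|\cdot\|_{5\Gamma}$. Take $w_i=\ell:=N/(2(m+5)\Gamma)$ on $C$, and $w_i=0$ elsewhere. The right side of (22) is then at most $e^{5\Gamma|v|+|C|}\|\rho\|$.

The quantity $(Z_i-A_i)f$ is the average of $f(0)-f(\theta_i)$ over $[-\pi,\pi]$. It is thus the integral of $f'$ against a signed measure of total mass at most $\pi$. So $L^{C,B}\rho$ is the integral of $\prod_{i\in C}\partial_{\theta_i}L_\theta\rho$ against a signed measure on real $\theta$ of mass at most $\pi^{|C|}$. Cauchy's estimate on discs of radius $\ell$, followed by (22), gives

$$\|L^{C,B}\rho\|\le\varepsilon^{|C|}\|\rho\|,\qquad \varepsilon=\frac{\pi e}\ell\le\frac1{8m(D+1)}. \tag{24}$$

The last inequality follows from (9).

*Contraction.* Let $\Delta(\rho)=\max_i\|(1-Q_i)\rho\|$. We claim that

$$\Delta(L\rho)\le\tfrac12\Delta(\rho). \tag{25}$$

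Fix $j\in\Lambda$. By (18), $(1-Q_j)L=(1-Q_j)L^{\{j\},\emptyset}$. We expand this operator along paths starting at $j$.

Suppose a term $L^{C,B}$ has been reached, where $C$ is a path from $j$ with steps in $-U$ and endpoint $i$. Let $l_1,\dots,l_s$ be the sites of $(i-U)\cap\Lambda$ which are not in $B$. They are not in $C$ either, because the first coordinate decreases along the path. Telescoping $Z_{l_1}\cdots Z_{l_s}$ gives

$$L^{C,B}=L^{C,\,B\cup\{l_1,\dots,l_s\}}+\sum_{a=1}^sL^{C\cup\{l_a\},\,B\cup\{l_1,\dots,l_{a-1}\}} . \tag{26}$$

Call the first term final. Expand each of the others again, with $l_a$ as the new endpoint. The process stops because $\Lambda$ is finite.

Each path produces at most one final term, so there are at most $m^{n-1}$ final terms with $|C|=n$. A final term satisfies the hypothesis of (19) at its endpoint $i$, so it acts on $\rho$ only through $(1-Q_i)\rho$. By (24),

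$$\|(1-Q_j)L\rho\|\le(2D+2)\sum_{n\ge1}m^{n-1}\varepsilon^n\,\Delta(\rho)\le\tfrac12\Delta(\rho).$$

This proves (25).

*Measures of bounded variation.* Given $\mu$, $S$ and $t$, let $\Lambda$ be the sum of $S$ and $t+1$ copies of $U\cup\{0\}$. Then $|\Lambda|\le\mathrm{const}\,|S|(t+1)^d$. By finite range, both terms in (11) can be computed in the finite system, starting from the marginal $\mu_\Lambda$.

Put $k=\lfloor t/2\rfloor$ and $n=2^k$. Let $\rho$ be the convolution of $\mu_\Lambda$ with $K_n$ in every coordinate. Translating one coordinate by $s$ changes $\mu_\Lambda$ by at most $|s|\operatorname{Var}\mu$ in total variation. Also

$$\int|s|K_n(s)\,ds\le\pi\Bigl(\int\sin^2\tfrac s2\,K_n(s)\,ds\Bigr)^{1/2}=\frac\pi{\sqrt{2(n+1)}} .$$

So $\rho\,dx$ and $\mu_\Lambda$ differ by at most $\pi|\Lambda|2^{-k/2}\operatorname{Var}\mu$ in total variation.

Bernstein's inequality in $L^1$ [14] gives $\|\partial^\alpha\rho\|_{L^1}\le n^{|\alpha|}$. Taylor's series then yields $\|\rho\|_n\le1$. Applying (23) $k$ times lowers the index from $n$ to at most $4\Gamma+1\le5\Gamma$. Thus $\|L^k\rho\|\le1$, and (25) gives

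$$\Delta(L^t\rho)\le(2D+2)\,2^{-(t-k)}.$$

Apply (20) to $L^t\rho$, and recall that $L$ and $W_\Lambda$ do not increase total variation. The left side of (11) is then at most

$$\Bigl((4D+4)\,|S|\,2^{-(t-k)}+2\pi|\Lambda|\,2^{-k/2}\operatorname{Var}\mu\Bigr)\|\varphi\|_\infty .$$

Since $(t+1)^d2^{-t/4}\le\mathrm{const}\cdot2^{-t/5}$, this proves (III).

## Appendix D. Nearest neighbour Ising coupling

Consider the square lattice $\mathbb L=\mathbb Z^2\cup(\mathbb Z^2+(\frac12,\frac12))$, with bonds $(\pm\frac12,\pm\frac12)$. We use the following facts about its Ising model in zero field.

- The finite volume measures with plus or minus boundary conditions converge to translation invariant Gibbs states $\gamma^\pm$. These coincide exactly when $J\le J_c$. For $J>J_c$ their magnetisation is the right side of (15) [19, 20].
- Every Gibbs state is a convex combination of $\gamma^+$ and $\gamma^-$ [21].
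- At $J_c$, the correlation of two spins separated by $n$ diagonal steps is asymptotic to a positive constant times $n^{-1/4}$ [22].

Place the new spin $\sigma_i'$ at $i+(\frac32,\frac32)$. Its neighbours in $\mathbb L$ are the sites $i+U$, and (13) is its Ising conditional law. So $P$ resamples one sublattice given the other, and then applies a translation of $\mathbb L$. Hence $P\nu^\pm=\nu^\pm$. Since $J\ge0$, $P$ preserves stochastic order.

Let $\delta_+$ be the point mass on the all plus configuration. The measure $P^t\delta_+$ is translation invariant, so the drift plays no role. It is the law of the last updated sublattice when the two sublattices of $\mathbb L$ are resampled alternately.

Freezing all spins outside a finite box at $+1$ gives a dominating process. This is a finite Markov chain, which converges to the Ising measure in the box with plus boundary conditions. Letting the box grow, we get $\limsup_t(P^t\delta_+)(f)\le\nu^+(f)$ for every increasing local $f$. On the other hand, $P^t\delta_+$ dominates $P^t\nu^+=\nu^+$. Increasing local functions span all local functions, so by symmetry

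$$P^t\delta_\pm\longrightarrow\nu^\pm . \tag{27}$$

Suppose $J\le J_c$. Every $P^n\nu$ lies between $P^n\delta_-$ and $P^n\delta_+$. Hence $P^n\nu\to\nu^+$ on local functions, uniformly in $\nu$. With (IV), this gives uniqueness of the SRB measure.

For the convergence statement, use $W^{n+1}=HP^nR$ to write

$$T^{t+n+1}\mu-HP^nR\,T^t\mu=\sum_{k=0}^nW^{n-k}(T-W)T^{t+k}\mu .$$

The adjoint of $W$ preserves continuous local functions. So for fixed $n$, the right side tends weakly to zero as $t\to\infty$, by (III). Letting $n\to\infty$ afterwards proves (V).

For (VI), let $\nu$ be translation invariant and stationary. A standard entropy argument shows that it is the marginal of a Gibbs state, as follows. Let $\gamma$ be the joint law on $\mathbb L$ of $\sigma\sim\nu$ and its update $\sigma'$. The two marginals are equal, so the conditional entropies per site satisfy $\mathsf h(\sigma|\sigma')=\mathsf h(\sigma'|\sigma)$. Moreover,

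$$\mathsf h(\sigma'|\sigma)=\nu\Bigl(\ln2\cosh\bigl(J\textstyle\sum_u\sigma_u\bigr)\Bigr)-J\sum_u\gamma(\sigma_0'\sigma_u)=-\gamma\bigl(\ln p(\sigma_0|\sigma'_{-U})\bigr). \tag{28}$$

The second equality uses translation invariance and the fact that $-U$ is a translate of $U$.

By Pinsker's formula [23], $\mathsf h(\sigma|\sigma')$ is the entropy of $\sigma_0$ given $\sigma'$ and the lexicographically earlier spins of $\sigma$. So (28) says that this conditional law has zero relative entropy with respect to $p(\cdot|\sigma'_{-U})$. Given $\sigma'$, the spins $\sigma_i$ are therefore independent with their Ising conditional laws. The same holds for $\sigma'$ given $\sigma$, by construction.

Thus $\gamma$ has the Ising conditional law at every site of $\mathbb L$, and is a Gibbs state. It follows that $\nu$ is a convex combination of $\nu^\pm$. As $H$ is injective and commutes with translations, (IV) gives the classification in (VI). The convergence statement in (VI) follows from (II) and (27).

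Finally, (12) with $r=r_+-r_-$ gives the identity in (VII), and hence (15). The sites $0$ and $(n,0)$ are $n$ diagonal steps apart in $\mathbb L$, which gives the decay at $J_c$.
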